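\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bi}{\mathrm{b}}
\newcommand{\de}{\mathrm{d}}

\title{Lagrangian links and disk potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n>3$, and consider a link of closed orientable monotone Lagrangian submanifolds of $\R^{2n}$, of arbitrary topology and with arbitrary monotonicity constants. We show that the link is smoothly split if and only if no component links the Maslov cycle of another. Two spin components can be linked only if the part of least area of their combined disk potential is a single monomial, and this exception does occur. We also show that Lagrangian Whitney sphere links with double points of grading at least two have trivial Hopf linking number in all dimensions, that Hamiltonian isotopic orientable exact Lagrangians which avoid a third are smoothly isotopic in its complement, and that the smooth knot type of a monotone spin Lagrangian which fibers over the circle is determined by its Lagrangian regular homotopy class. The proofs express the Hatcher--Quinn disjunction obstruction as a determinant in Floer theory.
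\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}
The recent counterexample to the nearby Lagrangian conjecture \cite{OAI} shows that Lagrangian submanifolds can knot in subtle ways up to Hamiltonian isotopy. The more basic question of how they can knot and link \emph{smoothly} has been answered only for special manifolds. There are two obstructions to separating disjoint closed $n$-manifolds in $\R^{2n}$ when $n>3$: homological linking, and a secondary Hopf linking number in $\Z/2\Z$. Dimitroglou Rizell and Evans \cite{DRE} showed that the first vanishes for monotone tori with equal monotonicity constants. Ekholm and Smith \cite{ES} showed that the second vanishes for Lagrangian Whitney sphere links of grading $n>4$. Here we compute both obstructions at once, for orientable Lagrangians of arbitrary topology, in terms of the holomorphic disks of Maslov index two that they bound.

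Lagrangians will be connected and oriented throughout. We call a Lagrangian submanifold $L$ \emph{positive} if it is equipped with a compatible almost complex structure $J_L$ for which all non-constant holomorphic disks on $L$ have Maslov index at least $2$, and those of index $2$ are regular. Monotone Lagrangians are positive for generic $J_L$, see \cite{Laz}. So are exact Lagrangians, and product tori of any radii with the standard complex structure \cite{CO}.

For disjoint closed Lagrangians $L,K\subset\R^{2n}$ we write
\[
\lambda(L,K)\in H_1(L;\Z)\cong H_n(\R^{2n}\setminus L;\Z)
\]
for the class of $K$ in the complement of $L$. Its Maslov index $\mu(\lambda(L,K))$ is the linking number of $K$ with the Maslov cycle of $L$. A link is \emph{split} if it is smoothly isotopic to one whose components lie in disjoint balls.

\begin{Theorem}\label{Thm:split}
Let $n>3$, and let $L_1,\dots,L_r\subset\R^{2n}$ be disjoint closed positive Lagrangians. Then their union is split if and only if $\mu(\lambda(L_i,L_j))=0$ for all $i\ne j$. This is always the case if the $L_i$ are monotone with minimal Maslov number $\ge 3$.
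\end{Theorem}

In particular, Hopf linking never occurs on its own. The remaining integer obstruction is also strongly constrained. If $L$ is spin, let $n_\beta\in\Z$ count the disks of Maslov index $2$ and boundary class $\beta\in H_1(L;\Z)$ through a generic point of $L$. The \emph{disk potential} of $L$ is $W_L=\sum n_\beta z^\beta$.

\begin{Theorem}\label{Thm:monomial}
Let $n\ge2$, and let $L,K\subset\R^{2n}$ be disjoint closed positive spin Lagrangians such that $\lambda(L,K)$ and $\lambda(K,L)$ are not both zero. Then among all the classes $\beta$ on $L$ or on $K$ with $n_\beta\ne0$ there is exactly one of least area, and it has $n_\beta=\pm1$. If this class lies on $L$, then $\lambda(L,K)$ is a multiple of $\beta$ and $\lambda(K,L)=0$.
\end{Theorem}

In Section \ref{Sec:examples} we show that every multiple occurs, and that Theorem \ref{Thm:split} fails without positivity.

\begin{Corollary}\label{Cor:split}
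For $n>3$, a link of closed positive spin Lagrangians in $\R^{2n}$ is split in each of the following cases:
\begin{enumerate}
\item the components are all Hamiltonian isotopic to one another;
\item the components are monotone tori with the same monotonicity constant;
\item no component has a potential whose part of least area is of the form $\pm z^\beta$.
\end{enumerate}
\end{Corollary}

These results come from a single formula. Move $L$ far away from $K$ by a Hamiltonian isotopy. The intersection points that appear on the way form a closed $1$-manifold, whose twisted framed bordism class $\gamma$ is, by work of Hatcher and Quinn \cite{HQ}, the complete obstruction to splitting. The Floer complex of the pair is zero at both ends of the isotopy. It is therefore built from elementary pieces in two ways, once by the births of intersection points and once by their deaths. Comparing determinants, we find in Theorem \ref{Thm:formula} that
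\begin{equation}\label{eq:intro}
z^{\gamma}=\bigl(\pm(W_L-W_K)\bigr)^{\mu(\gamma)/2}\cdot\bigl(1+\text{terms of positive area}\bigr).
\end{equation}
The monomial on the left records homological linking in its exponent and Hopf linking in its sign.

The formula also holds for certain immersed spheres. Following \cite{ES}, the \emph{Hopf linking number} of two maps $\phi,\psi\colon S^n\to\R^{2n}$ with disjoint images is the class of the Gauss map $(\phi(x)-\psi(y))/|\phi(x)-\psi(y)|$ in $[S^n\times S^n,S^{2n-1}]\cong\Z/2\Z$. We call a Lagrangian immersion $S^n\to\R^{2n}$ \emph{positive} if it is self-transverse, has embedded Legendrian lift, and all its double points have Maslov grading at least $2$. The double point of the Whitney sphere has grading $n$.

\begin{Theorem}\label{Thm:whitney}
Let $\phi\colon S^n\to\R^{2n}$ be a positive Lagrangian immersion, $n\ge2$.
\begin{enumerate}
\item The Hopf linking number of $\phi$ with any disjoint positive Lagrangian immersion of $S^n$ is zero.
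\item Let $n>3$, and let $K$ be a monotone Lagrangian disjoint from $\phi$, closed or cylindrical at infinity, with minimal Maslov number $\ge3$. Then $\phi$ is null-homotopic in $\R^{2n}\setminus K$.
\end{enumerate}
\end{Theorem}

Part (1) was proved in \cite[Theorem 1.4 and Proposition 6.2]{ES} for spheres with a single double point of grading $n$, when $n\ne3,4$; the cases $n=3,4$ were left open there. Part (2) removes the hypothesis on closed geodesics from \cite[Theorem 1.3]{ES}, for orientable $K$.

Nor is the formula special to Euclidean space.

\begin{Theorem}\label{Thm:liouville}
Let $X$ be a Liouville manifold of dimension $2n>6$. Let $L,K\subset X$ be positive Lagrangians which bound no holomorphic disks of Maslov index $2$, for example exact ones, with $L$ closed and $K$ closed or cylindrical at infinity. Let $\phi$ be a Hamiltonian diffeomorphism such that $L$ and $\phi(L)$ are both disjoint from $K$. Then $\phi|_L$ is smoothly isotopic to the inclusion within $X\setminus K$.
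\end{Theorem}

Finally, applying Theorem \ref{Thm:monomial} to a Lagrangian and a push-off of it gives an unknotting theorem.

\begin{Theorem}\label{Thm:unknot}
Let $L$ be a closed spin $n$-manifold which fibers over the circle, $n>3$. Any two monotone Lagrangian embeddings $L\to\R^{2n}$ which are homotopic through Lagrangian immersions are smoothly isotopic.
\end{Theorem}

The passage from unlinking to unknotting is due to Borrelli \cite{Bo} and to Dimitroglou Rizell and Evans \cite{DRE}. The latter proved Theorem \ref{Thm:unknot} for tori, for some other aspherical manifolds with a fibration representing the Maslov class, and for some embeddings of $S^1\times S^{n-1}$. Nemirovski \cite{Ne} has since classified all Lagrangian embeddings of $S^1\times S^{n-1}$ up to smooth isotopy, using Luttinger surgery as in \cite{EP,Bo}. That disk counts obstruct linking was discovered by C\^ot\'e \cite{Co} for tori in $\R^4$, see also \cite{CDR}. The results of \cite{ES} on nearby fibers were extended to nearby cocores in \cite{ADP}. The unlinking arguments of \cite{DRE,ES,Co} push the holomorphic disks on one component off the other by stretching the neck, which is the source of their hypotheses on geodesics. We never need to control where the disks lie.

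Our method belongs instead to the study of torsion in Floer theory, as developed by Sullivan \cite{Su}, Lee \cite{Lee} and, in the presence of a potential, Charette \cite{Ch}. We borrow from Abouzaid and Kragh \cite{AK} the device of cutting an isotopy into short steps with triangular continuation maps. The relation between framed curves of critical points and algebraic $K$-theory goes back to pseudoisotopy theory \cite{HW}. What is new is the identification of the determinant, sign included, with the disjunction obstruction, together with the formula \eqref{eq:intro}. We do not treat non-orientable Lagrangians, or isotopy when $n=3$.

\section{Intersection curves of Lagrangian isotopies}\label{Sec:curves}
In this section we define the obstruction $\gamma$ in a form suited to Floer theory.

\subsection{Conventions}\label{sec:conventions}
Let $X$ be a Liouville manifold of dimension $2n\ge4$. All almost complex structures are of contact type at infinity. Each of $L$ and $K$ is either a positive Lagrangian submanifold or, when $X=\R^{2n}$, a positive immersed sphere. We assume that $L$ is closed and that $K$ is closed or cylindrical at infinity. Let $\phi_t$, $0\le t\le1$, be a compactly supported Hamiltonian isotopy, put $L_t=\phi_t(L)$, and suppose that $L_0$ and $L_1$ are disjoint from $K$.

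After a small perturbation of the isotopy,
\[
M=\{(t,x,y)\in[0,1]\times L\times K \,:\, \phi_t(x)=y\}
\]
is a transversely cut out closed $1$-manifold which avoids the double points of $L$ and $K$, and $t|_M$ is a Morse function with distinct critical values. We call its critical points \emph{cusps}; the minima are \emph{births} and the maxima are \emph{deaths}. The cusps divide $M$ into \emph{arcs}. Along the arcs $L_t$ and $K$ are transverse, and at a cusp their tangent spaces meet in a line.

Let $\PP$ be the space of quadruples consisting of $(t,x,y)\in[0,1]\times L\times K$ and a path in $X$ from $\phi_t(x)$ to $y$. Constant paths give a map $M\to\PP$. We fix a component $P$ of $\PP$ and consider only the part of $M$ in $P$. Put $H=H_1(P;\Z)$. For each $t$, a loop in $P$ is homotopic to an annulus with boundary on $L_t$ and $K$. Area and Maslov index thus define homomorphisms $\omega\colon H\to\R$ and $\mu\colon H\to2\Z$.

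Let $F\to P$ be the oriented frame bundle of $TL\oplus TK$, let $G=H_1(F;\Z)$, and let $\eta\in G$ be the class of the non-trivial loop in a fiber. The Serre spectral sequence gives an exact sequence
\begin{equation}\label{eq:G}
H_2(P;\Z)\xrightarrow{\ w_2(TL\oplus TK)\ }\Z/2\Z\xrightarrow{\ \eta\ }G\longrightarrow H\longrightarrow0.
\end{equation}
We regard $\omega$ and $\mu$ as functions on $G$ too.

\subsection{The linking invariant}\label{sec:gamma}
Fix an auxiliary compatible almost complex structure $J$, and choose oriented orthonormal frames $e$ of $TL_t$ and $f$ of $TK$ along $M$. The frame $e$ identifies $(TX,TL_t)$ with $(\C^n,\R^n)$, and $f$ then becomes a map $A\colon M\to U(n)$. The projection $TK\to TX/TL_t$ has matrix $D=\operatorname{Im}A$. The tangent line of $M$ projects isomorphically to the kernel of the surjection
\[
(b\,|\,D)\colon\R\oplus\R^n\longrightarrow\R^n,
\]
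where $-b$ is the normal velocity of $L_t$. This kernel is spanned by the vector of signed maximal minors of $(b\,|\,D)$, whose first entry is $\det D$. We use this vector to orient $M$. Call an arc \emph{odd} if $\det D>0$ on it and \emph{even} otherwise. Thus $t$ increases along odd arcs and decreases along even ones, and each cusp joins an even arc to an odd arc.

Placing the vector of minors above $(b\,|\,D)$ as a first row gives a map $M\to GL^+(n+1,\R)$. For a component $C$ of $M$, let $\nu(C)\in\Z/2\Z$ be the homotopy class of this map on $C$. The frames lift $M$ to $F$, and so give a class $[M,e,f]\in G$. Define
\begin{equation}\label{eq:gamma}
\gamma=[M,e,f]+\sum_{C}(\nu(C)+1)\,\eta\ \in G,
\end{equation}
and let $\ell=[M]\in H$ be its image.

\subsection{Removing intersections}
Transversality gives a stable isomorphism between $TM$ and the pull-back of the virtual bundle $\xi=TL+TK-TX$ over $\PP$. Hence $M$ defines a class in the twisted framed bordism group $\Omega_1(\PP;\xi)$. By Lemma \ref{Lem:bordism} in the appendix, this class vanishes if and only if $\gamma=0$ for every component $P$. We use the following case of the disjunction theorem of Hatcher and Quinn \cite[Theorem 2.2 and Section 4]{HQ}; see also \cite{KW} for the statement about homotopies.

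\begin{Theorem}[Hatcher--Quinn]\label{Thm:HQ}
Let $n>3$, let $K$ be a properly embedded, possibly disconnected $n$-manifold in a $2n$-manifold $X$, and let $\phi_t\colon L\to X$ be a homotopy of maps from a closed $n$-manifold, with $\phi_0$ and $\phi_1$ disjoint from $K$. If the class of the intersection curve in $\Omega_1(\PP;\xi)$ vanishes, then $\phi_0$ and $\phi_1$ are homotopic in $X\setminus K$. If $\phi_t$ is an isotopy of embeddings, then they are isotopic in $X\setminus K$.
\end{Theorem}

\section{Floer complexes along an isotopy}\label{Sec:floer}
In this section we prove the formula \eqref{eq:intro}, in the setting of Section \ref{sec:conventions}.

\subsection{The Floer complex}\label{sec:complex}
Let $R=\Z[G]/(1+z^\eta)$, where $z^g$ denotes the element $g\in G$ of the group ring. If $\eta=0$ then $R=(\Z/2\Z)[H]$. Otherwise $R$ is a free abelian group with one generator for each element of $H$. In both cases $g\mapsto z^g$ is injective. Spin structures on $L$ and $K$, if they exist, identify $R$ with $\Z[H]$. Let $\Lambda$ be the Novikov completion of $R$, consisting of series with finitely many terms below each value of $\omega$. Let $\Lambda_+$ consist of the series all of whose terms have $\omega>0$. Then $\Lambda$ is a commutative ring and $1+\Lambda_+$ is a group of units.

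We recall the standard facts we need. Let $\Sigma\subset U(n)$ be the set of $A$ for which $A\R^n$ is not transverse to $\R^n$. Over $U(n)\setminus\Sigma$ there is a local system $o$ of infinite cyclic groups, the orientation lines of Cauchy--Riemann operators on the half-plane. A transverse intersection point $x$ with frames $e,f$ thus has an orientation line $o_x$. A rigid Floer strip or continuation strip from $x$ to $y$, together with frames of the two Lagrangians along its boundary extending those at the ends, induces an isomorphism $o_x\to o_y$. This isomorphism varies continuously in families, and is the identity for a constant continuation strip with constant frames. It changes sign when either boundary frame is twisted by a generator of $\pi_1SO(n)$. Consequently $o$ has monodromy $-1$ along such a twist of $f$. For these facts see \cite[Section 11]{Se}, \cite[Chapter 8]{FOOO} and \cite{Za}.

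Let $\tilde F\to F$ be the covering with deck group $G$. For each arc of $M$, choose a lift to $\tilde F$ and a generator of $o$ along it. If $t$ is not the time of a cusp, let $C(t)$ be the free $\Z/2\Z$-graded $\Lambda$-module on the arcs present at time $t$. A rigid strip with framed boundary is a path in $F$. If it lifts to a path from $\tilde x$ to $g\tilde y$, we let it contribute $\pm z^gy$ to $dx$. Since $z^\eta=-1$, this contribution is independent of the boundary frames, compare \cite{Re}. Lifted intersection points have integer degrees, of the parity fixed above, such that a strip from $\tilde x$ to $\tilde y$ has index $|\tilde x|-|\tilde y|$, and $|g\tilde x|=|\tilde x|-\mu(g)$.

We use generic paths of almost complex structures, equal to $(\phi_t)_*J_L$ on the boundary mapping to $L_t$ and to $J_K$ on the other. Then continuation maps commute with $d$, and
\begin{equation}\label{eq:curvature}
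d^2=W\cdot\mathrm{id},\qquad W=W_L-W_K\in\Lambda .
\end{equation}
Here $W_L$ and $W_K$ count the disks of Maslov index $2$ through the two endpoints of any generic path in $P$, weighted by the loops in $F$ given by their framed boundaries. This is the argument of \cite{Oh}, see also \cite{Au}: there are no holomorphic spheres, and by positivity a disk bubble lowers the index by at least $2$. So in the moduli spaces of dimension at most one, the only bubbling is that of a single disk of index $2$ on a constant Floer strip.

For a positive immersed sphere we count strips whose boundaries lift to $S^n$, and the potential is zero, compare \cite{AB}. Indeed, by exactness a tree of bubbles on the sphere has positive area only if it is attached at a corner of the strip, at a double point $a$ where the tree has its positive puncture. By the dimension formula of \cite{EES}, such a corner lowers the dimension of the space of parametrized strips by the grading of $a$, which is at least $2$. A strip with a corner is not constant, because $M$ avoids the double points. So these degenerations do not occur in dimension at most one.

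\begin{Theorem}\label{Thm:formula}
Let $k=\mu(\gamma)/2$. If $k\ne0$ then $W$ is a unit of $\Lambda$. In all cases
\[
z^\gamma\in(\sigma W)^k\cdot(1+\Lambda_+),
\]
where $\sigma=\pm1$ depends only on $n$ and on orientation conventions, and $W^0=1$.
\end{Theorem}

The proof occupies the rest of this section.

\subsection{Short isotopies}
Fix almost complex structures depending smoothly on $t$, to be perturbed slightly at the finitely many times where we form Floer complexes. Fix $t_*\in[0,1]$, and disjoint small balls around the finitely many points of $L_{t_*}\cap K$. A strip is \emph{local} if it lies in one of these balls. For $t$ near $t_*$, each lifted point $\tilde x$ of $L_t\cap K$ is near a lifted point of $L_{t_*}\cap K$. Let $a(\tilde x)$ be the action of the latter, so that $a(g\tilde x)=a(\tilde x)-\omega(g)$.

\begin{Lemma}\label{Lem:local}
For $t,t'$ sufficiently close to $t_*$, every strip from $\tilde x$ to $\tilde y$ which contributes to the differential of $C(t)$, or to the continuation map $C(t)\to C(t')$, is either local or has $a(\tilde x)>a(\tilde y)$. Near a transverse point of $L_{t_*}\cap K$, the local continuation strips send the generator to the generator on the same arc.
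\end{Lemma}

\begin{proof}
The energy of the strip is at most $a(\tilde x)-a(\tilde y)$ plus an error which tends to zero as $t,t'\to t_*$. If $a(\tilde x)\le a(\tilde y)$ the energy is therefore arbitrarily small, and by Gromov compactness the strip is uniformly close to a point of $L_{t_*}\cap K$. At a transverse point the constant strip is regular, and the second claim follows from the implicit function theorem.
\end{proof}

Near a cusp, on the side where its two arcs exist, we denote the two intersection points by $q$ and $p$, where $|\tilde q|=|\tilde p|+1$ for neighboring lifts. The matrix $A$ crosses the smooth part of $\Sigma$ transversely at the cusp, and the side containing $q$ is determined by the Maslov co-orientation of $\Sigma$. Let $v\in\R^n\cap A\R^n$ be the unit vector at the cusp which points from $q$ towards $p$.

\begin{Lemma}\label{Lem:cusp}
The local strips from $q$ to $p$, with nearly constant frames, sum to an isomorphism $o_q\to o_p$. It depends only on the pair $(A,v)$ at the cusp, and it does so continuously.
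\end{Lemma}

\begin{proof}
In Darboux coordinates depending on $t$ we have $L_t=\R^n$, and $K$ is the graph of $dh_t$. Consider a compact connected family of such local data, including the almost complex structures. For $|t-t_*|$ uniformly small, the local strips have small energy and stay close to the cusp. They cannot bubble, and they cannot break since there is no third intersection point. Their signed count is thus constant in the family.

For fixed $(A,v)$, the choices of coordinates compatible with the frame $e$, and of almost complex structures, form connected spaces. The functions $h_t$ which describe a birth are those with prescribed Hessian at the cusp and with prescribed signs of $\partial_v^3h$ and $\partial_t\partial_vh$; they form a convex set. Reversing $t$ exchanges births and deaths, and does not change the local strips. This proves the second statement.

For the first, a change of coordinates puts $h_t$ in the form $x_1^3-sx_1+\sum_{j>1}\pm x_j^2$ with $s>0$ small. For the standard complex structure there is then exactly one local strip. It is the bigon in the first coordinate and is constant in the others, and it is regular.
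\end{proof}

A cusp $c$ joins an even arc $\alpha$ to an odd arc $\alpha'$. Define $g_c\in G$ by requiring that the lift $\tilde\alpha$ meets $g_c\tilde\alpha'$ at $c$, and let $s_c=\pm1$ be the sign of the isomorphism of Lemma \ref{Lem:cusp} in the chosen generators. Put $\bar\alpha=s_cz^{g_c}\alpha'$. Let $E_c$ be the free $\Lambda$-module on $\alpha$ and $\alpha'$, with the operator
\begin{equation}\label{eq:elementary}
\begin{aligned}
d\alpha&=\bar\alpha, & d\bar\alpha&=W\alpha &&\text{if $q$ lies on $\alpha$},\\
d\alpha&=W\bar\alpha, & d\bar\alpha&=\alpha &&\text{if $q$ lies on $\alpha'$}.
\end{aligned}
\end{equation}
In the second case we call the cusp \emph{odd}. In both cases $dq=up$, where the unit $u$ is the contribution of the local strips to the Floer differential, and $d^2=W$.

Consider two modules with operators $d$ which have the same set of arcs as basis. We call a map between them \emph{simple} if it preserves parity, commutes with $d$, and has determinant in $1+\Lambda_+$ in each parity. Simple maps are invertible, and are closed under inverses, compositions and direct sums.

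\begin{Proposition}\label{Prop:simple}
There is a simple map
\[
\Psi\colon\bigoplus_{c\ \mathrm{birth}}E_c\longrightarrow\bigoplus_{c\ \mathrm{death}}E_c .
\]
\end{Proposition}

\begin{proof}
Each arc has one birth and one death, so both sides have the set of all arcs as basis.

Suppose that $t_*$ is not the time of a cusp, and that $t,t'$ are close to $t_*$. By Lemma \ref{Lem:local}, the matrix of the continuation map is the identity plus a matrix whose $(y,x)$-entry contains only terms $z^g$ with $a(\tilde x)-a(\tilde y)+\omega(g)>0$. In each product in the expansion of the determinant the values of $a$ cancel. The determinant in each parity is therefore in $1+\Lambda_+$, and the map is simple.

Suppose next that $t_*$ is the time of a birth $c$ and that $t<t_*<t'$. Define $E_c\to C(t')$ by $q\mapsto q$ and $p\mapsto u^{-1}dq$, where $d$ is the full Floer differential. By \eqref{eq:curvature} this commutes with $d$. Adding the continuation map gives $C(t)\oplus E_c\to C(t')$. By Lemmas \ref{Lem:local} and \ref{Lem:cusp} its matrix has the form just described, so it is simple. At a death, the same construction with time reversed gives a simple map $C(t')\oplus E_c\to C(t)$, which we invert.

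Choose a short interval around each cusp, and subdivide the rest of $[0,1]$ into finitely many short intervals. Compose the resulting maps, each extended by the identity on the modules $E_c$ of the births yet to come and of the deaths already passed. Since $C(0)=C(1)=0$, the composition is the required map.
\end{proof}

\subsection{Determinants}
The potential may vanish or be a zero divisor, so we cannot simply divide by it. The next lemma avoids doing so.

\begin{Lemma}\label{Lem:det}
Let $W$ be an element of a commutative ring. For $i+j=i'+j'$, put
\[
d_0=\diag(I_i,WI_j),\qquad d_1=\diag(WI_i,I_j),
\]
and define $d_0',d_1'$ in the same way from $i',j'$. Suppose that $f_1d_0=d_0'f_0$ and $f_0d_1=d_1'f_1$. Then $\det f_1=W^{j'-j}\det f_0$ if $j'\ge j$, and $\det f_0=W^{j-j'}\det f_1$ if $j\ge j'$.
\end{Lemma}

\begin{proof}
Comparing blocks in the two equations shows that
\[
f_0=\begin{pmatrix}B_1&WB_2\\ B_3&B_4\end{pmatrix},\qquad
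f_1=\begin{pmatrix}B_1&B_2\\ WB_3&B_4\end{pmatrix}.
\]
It suffices to treat the case where $W$ and the entries of the $B_m$ are indeterminates over $\Z$. There $f_1d_0=d_0'f_0$ gives $W^j\det f_1=W^{j'}\det f_0$, and we may cancel.
\end{proof}

A component $C$ of $M$ has an even number $2m$ of cusps, with $m\ge1$. Put
\[
\varepsilon(C)=(-1)^{m-1}\prod_{c\in C}s_c .
\]
This is independent of the chosen generators of $o$, since each arc has two ends.

\begin{Lemma}\label{Lem:monodromy}
If $k\neq0$ then $W$ is a unit. In all cases
\[
z^{[M,e,f]}\prod_C\varepsilon(C)\ \in\ W^k\cdot(1+\Lambda_+).
\]
\end{Lemma}

\begin{proof}
Let $U_\bi$ be the isomorphism from the span of the even arcs to the span of the odd arcs which sends $\alpha$ to the element $\bar\alpha$ defined at its birth. Define $U_\de$ in the same way using deaths. Let $j_\bi$ and $j_\de$ be the numbers of odd births and odd deaths, and let $\Psi_0,\Psi_1$ be the even and odd parts of $\Psi$. By \eqref{eq:elementary}, after reordering the arcs, Lemma \ref{Lem:det} applies to $f_0=\Psi_0$ and $f_1=U_\de^{-1}\Psi_1U_\bi$, with $j=j_\bi$ and $j'=j_\de$. Both determinants are units. Hence $W$ is a unit if $j_\bi\ne j_\de$, and
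\[
\det(U_\de^{-1}U_\bi)\in W^{j_\de-j_\bi}\cdot(1+\Lambda_+).
\]

The matrix $U_\de^{-1}U_\bi$ sends each even arc to a multiple of the next even arc along $M$. A component with $2m$ cusps gives a cycle of length $m$, of sign $(-1)^{m-1}$. Following the lifts around $M$ shows that
\[
[M,e,f]=\sum_{c\ \mathrm{birth}}g_c-\sum_{c\ \mathrm{death}}g_c .
\]
Thus $\det(U_\de^{-1}U_\bi)=z^{[M,e,f]}\prod_C\varepsilon(C)$.

Finally, the relation $|\tilde q|=|\tilde p|+1$ says that $\mu(g_c)=|\tilde\alpha'|-|\tilde\alpha|-1$ at an odd cusp, and that $\mu(g_c)=|\tilde\alpha'|-|\tilde\alpha|+1$ at any other. Subtracting the sum over deaths from the sum over births gives $\mu(\gamma)=2(j_\de-j_\bi)$.
\end{proof}

\subsection{Relating signs and framings}
It remains to compare the sign $\varepsilon(C)$ with the framing in \eqref{eq:gamma}.

\begin{Lemma}\label{Lem:sign}
There is a universal sign $\sigma$ such that $\varepsilon(C)=(-1)^{\nu(C)+1}\sigma^{\mu(C)/2}$ for every component $C$ of $M$.
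\end{Lemma}

\begin{proof}
By a \emph{marked loop} we mean a loop $A$ in $U(n)$ which meets $\Sigma$, and does so only transversely in its smooth part, together with a unit vector $v\in\R^n\cap A\R^n$ at each crossing. A component $C$ gives a marked loop, for which $\det A$ has degree $\pm\mu(C)/2$.

We first extend $\varepsilon$ and $\nu$ to all marked loops. For $\varepsilon$ this is done by Lemma \ref{Lem:cusp}. To define $\nu$ we need the vector $b$. At a cusp the tangent vector of $C$ has the form $(0,w)$, where $Aw$ is a positive multiple of $v$ if $C$ runs from $q$ to $p$, and a negative multiple otherwise. The vector of minors of $(b\,|\,D)$ is linear in $b$ at a crossing, so this condition confines $b$ to an open half-space there. Away from the crossings $(b\,|\,D)$ is onto for every $b$. For any marked loop, the possible loops $b$ therefore form a non-empty convex set, and $\nu$ is well defined.

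Both $\varepsilon$ and $(-1)^\nu$ are invariant under homotopies of marked loops. Both change sign when $A$ is multiplied on the right by a generator of $\pi_1SO(n)$.

We next find a normal form. The pairs consisting of a Lagrangian plane which meets $\R^n$ in a line, and a unit vector in that line, form a bundle over $S^{n-1}$ with contractible fibers. This space is connected, since $n\ge2$. We may thus arrange that $A\R^n=\R\oplus i\R^{n-1}$ and $v=(1,0,\dots,0)$ at every crossing. The space of Lagrangian planes transverse to $\R^n$ is contractible, so we may further arrange that $A\R^n$ has the form $e^{i\theta}\R\oplus i\R^{n-1}$ everywhere. After right multiplication by a loop in $SO(n)$ we then have
\[
A=\diag(e^{i\theta},i,\dots,i),\qquad\theta\colon S^1\to\R/2\pi\Z,
\]
where $\sin\theta$ has $2m$ zeros, all simple. It suffices to treat such loops.

The isomorphisms of Lemma \ref{Lem:cusp} for our fixed $v$, at $\theta=0$ and $\theta=\pi$, extend $o$ to a local system on the circle $\R/2\pi\Z$. Let $\sigma$ be its monodromy. Then $\prod s_c=\sigma^{\deg\theta}$, and so $\varepsilon=(-1)^{m-1}\sigma^{\deg\theta}$.

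To compute $\nu$, put $\rho=\sin\theta$, so that $D=\diag(\rho,1,\dots,1)$. Whether the loop runs from $q$ to $p$ at a crossing is decided by the sign of $\theta'$. Hence the first entry of $w$ has the sign of $\pm\theta'\cos\theta=\pm\rho'$, with the same choice of $\pm$ at all crossings. We may therefore take $b=(\mp\rho',0,\dots,0)$. The loop which defines $\nu$ is then
\[
\begin{pmatrix}\rho&\pm\rho'\\ \mp\rho'&\rho\end{pmatrix}\oplus I_{n-1}.
\]
Since $\rho$ has $2m$ simple zeros, the curve $(\rho,\rho')$ winds $m$ times around the origin. Thus $\nu\equiv m\pmod2$, and the lemma follows.
\end{proof}

Theorem \ref{Thm:formula} follows from Lemmas \ref{Lem:monodromy} and \ref{Lem:sign}, the definition \eqref{eq:gamma}, and $z^\eta=-1$. \qed

\section{Rigidity for Lagrangian links and knots}
We first extract the algebraic content of Theorem \ref{Thm:formula}, and then prove the results of Section \ref{Sec:intro}.

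\subsection{Consequences of the formula}\label{sec:consequences}
Suppose that $X=\R^{2n}$, so that $\PP=P\simeq L\times K$. We identify $H$ with $H_1(L;\Z)\oplus H_1(K;\Z)$, with signs chosen so that $\omega$ and $\mu$ restrict to the usual classes on both summands. In the spin case $W$ is then the difference of the potentials of Section \ref{Sec:intro}, and no term of $W_L$ cancels a term of $W_K$.

Suppose further that $L$ and $K$ are closed and embedded, and that the isotopy carries $L$ into a ball far from $K$. The projection of $M$ to $K$ is the intersection of $K$ with the trace of the isotopy, so it represents $\pm\lambda(K,L)$. Applying the same observation to the inverse isotopy gives
\begin{equation}\label{eq:ell}
\ell=\bigl(\pm\lambda(L,K),\,\pm\lambda(K,L)\bigr).
\end{equation}

\begin{Proposition}\label{Prop:vanishing}
In the setting of Section \ref{sec:conventions}:
\begin{enumerate}
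\item If $\mu(\ell)=0$, or if $W=0$, then $\gamma=0$.
\item Suppose that $X=\R^{2n}$, that $L$ and $K$ are closed and spin, and that $\gamma\ne0$. Then the part $W_{\min}$ of least area of $W$ is $\pm z^\beta$ for some $\beta\in H$, and $\ell=k\beta$ with $k\ne0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
If $W=0$ then it is not a unit, so $k=0$. If $k=0$ then the monomial $z^\gamma$ lies in $1+\Lambda_+$. It must then equal $1$, so $\gamma=0$.

In (2) we therefore have $k\ne0$, and $W^{|k|}$ has part of least area $\pm z^{\ell k/|k|}$. The ring $\Z[H]$ has no non-zero nilpotents, so this part equals $W_{\min}^{|k|}$. Hence $|\chi(W_{\min})|=1$ for every unitary character $\chi$ of $H$. By Parseval's identity, the squares of the integer coefficients of $W_{\min}$ sum to $1$. Thus $W_{\min}=\pm z^\beta$, and $\ell=k\beta$.
\end{proof}

\subsection{Proofs of the splitting results}

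\subsubsection{Proof of Theorem \ref{Thm:split}}
For a split link all the classes $\lambda(L_i,L_j)$ vanish. Conversely, suppose that their Maslov indices vanish. Translate $L_1$ into a distant ball, by a Hamiltonian isotopy cut off at infinity. By \eqref{eq:ell} and Proposition \ref{Prop:vanishing}, the invariant $\gamma$ vanishes with respect to each of the other components. Theorem \ref{Thm:HQ} then shows that $L_1$ is isotopic to its translate in the complement of their union. The new link satisfies the same hypotheses, so we can move the remaining components to distant disjoint balls in turn.

If there are no disks of Maslov index $2$, then $W=0$ for every pair. The classes $\lambda(L_i,L_j)$ then vanish by Proposition \ref{Prop:vanishing} and \eqref{eq:ell}. \qed

\subsubsection{Proof of Theorem \ref{Thm:monomial}}
By \eqref{eq:ell} we have $\gamma\neq0$, so Proposition \ref{Prop:vanishing}(2) applies. The class $\beta$ lies in one of the two summands of $H$, and hence so does $\ell=k\beta$. \qed

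\subsubsection{Proof of Corollary \ref{Cor:split}}
By Theorems \ref{Thm:split} and \ref{Thm:monomial}, it suffices to check that no pair of components has $W_{\min}=\pm z^\beta$. In case (3) this is immediate. In case (1) we transport the almost complex structure and spin structure of one component to the others. The two potentials of a pair then either both vanish or both contribute to $W_{\min}$. In case (2) all disks of Maslov index $2$ have the same area. Both potentials are non-zero, because a monotone torus with zero potential has non-zero Floer homology \cite{BC} and so cannot be displaced. Again both contribute to $W_{\min}$. \qed

\subsection{Proofs of Theorems \ref{Thm:whitney} and \ref{Thm:liouville}}
In both theorems $W=0$. By Proposition \ref{Prop:vanishing} and Lemma \ref{Lem:bordism}, the class of $M$ in $\Omega_1(\PP;\xi)$ vanishes for any Hamiltonian isotopy whose ends are disjoint from $K$. Theorem \ref{Thm:liouville} now follows from Theorem \ref{Thm:HQ}. So does part (2) of Theorem \ref{Thm:whitney}, since the complement of $K$ contains arbitrarily large balls, into one of which we can translate the sphere.

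For part (1), translate the first sphere far away in a generic direction. Then $M$ is the preimage of a regular value of the Gauss map, with its usual framing. Its bordism class is the Hopf linking number by the Pontryagin--Thom construction, since maps $S^n\times S^n\to S^{2n-1}$ are in the stable range for $n\ge2$. \qed

\subsection{Proof of Theorem \ref{Thm:unknot}}
We use the following consequence of the classification of Haefliger and Hirsch \cite{HH}, see also \cite[Section 6.2]{DRE}. Let $f_0,f_1\colon L\to\R^{2n}$ be embeddings of a closed connected oriented $n$-manifold, $n>3$. Suppose that they have nowhere zero normal fields $v_0,v_1$ such that the push-off of $f_i(L)$ along $v_i$ is null-homologous in $\R^{2n}\setminus f_i(L)$. If the monomorphisms $(df_i,v_i)\colon TL\oplus\R\to\R^{2n}$ are homotopic, then $f_0$ and $f_1$ are isotopic.

Let $\vartheta$ be a nowhere zero closed $1$-form on $L$. It determines a normal field along any Lagrangian immersion of $L$, continuously in the immersion. For a monotone embedding, which we suppress from the notation, let $K_\pm$ be the graphs of $\pm\delta\vartheta$ in a Weinstein neighborhood, with $\delta>0$ small. Put $\lambda_\pm=\lambda(L,K_\pm)$. It suffices to find a sign, depending only on $\vartheta$ and the Maslov class, for which $\lambda_\pm=0$.

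There is a compactly supported diffeomorphism $\psi$, $C^1$-close to the identity, which takes $L$ to $K_\pm$. If $J$ is a compatible almost complex structure near $J_L$, then $\psi^*J$ is tame, and $J$-holomorphic disks on $K_\pm$ correspond to $\psi^*J$-holomorphic disks on $L$. Since $L$ is monotone, it follows that $K_\pm$ is positive for generic $J$ and has the same counts $n_\beta$ as $L$. All classes $\beta$ of Maslov index $2$ have the same area $S$ on $L$. With a suitable sign convention, their areas on $K_\pm$ are $S\pm\delta\vartheta(\beta)$.

If $\lambda_\pm\ne0$, then by Theorem \ref{Thm:monomial} the unique class $\beta$ of least area for the pair $(L,K_\pm)$ lies on $L$. It follows that
\begin{equation}\label{eq:pushoff}
\beta\text{ is the only class in }W_L,\qquad\pm\vartheta(\beta)>0,\qquad\lambda_\pm\in\Z\beta .
\end{equation}
In particular at most one of $\lambda_+$ and $\lambda_-$ is non-zero.

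The difference $c=\lambda_+-\lambda_-$ is represented by the zero set of a generic homotopy of $1$-forms between $\vartheta$ and $-\vartheta$, so it does not depend on the embedding. If $c=0$, both classes vanish. If $c\ne0$, exactly one of them is non-zero, and $c=j\beta$ with $j\ne0$. Then $\mu(c)\vartheta(c)=2j^2\vartheta(\beta)$. By \eqref{eq:pushoff}, the sign of $\mu(c)\vartheta(c)$ decides which of the two classes vanishes, as required. \qed

\section{Linked examples}\label{Sec:examples}
The exceptional case of Theorem \ref{Thm:monomial} occurs in the complement of any Lagrangian. The construction is the analogue in higher dimensions of an example in \cite{Co}.

\begin{Lemma}
Let $n\ge3$, let $K\subset\R^{2n}$ be a closed Lagrangian, and let $k\in\Z$. There is a monotone Lagrangian $L\cong S^1\times S^{n-1}$ disjoint from $K$ with $\lambda(L,K)=k\beta$, where $\beta$ generates $H_1(L;\Z)$ and has Maslov index $2$.
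\end{Lemma}

\begin{proof}
Choose an $(n-1)$-sphere in $\R^{2n}\setminus K$ with any prescribed linking number with $K$. By the $h$-principle for subcritical isotropic embeddings \cite{EM} we may take it isotropic, with the formal data of the round sphere in $\R^n\subset\C^n$. A neighborhood of it is then symplectomorphic to a neighborhood of the zero section in $T^*S^{n-1}\times\C$. Let $L$ be the product of the zero section with a small circle. This circle has Maslov index $2$ and positive area, so $L$ is monotone. The coefficient of $\beta$ in $\lambda(L,K)$ is, up to a fixed sign, the prescribed linking number.
\end{proof}

Without positivity, Hopf linking can occur on its own.

\begin{Lemma}
For odd $n\ge5$ there is a Lagrangian link $L\cup K\subset\R^{2n}$ with both components diffeomorphic to $S^1\times S^{n-1}$, which has $\lambda(L,K)=0$ and $\lambda(K,L)=0$ but is not split.
\end{Lemma}

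\begin{proof}
By \cite[Lemma 7.2]{ES} there are disjoint Lagrangian spheres, each with one double point, whose Hopf linking number is non-zero. Since $n$ is odd, small Lagrange surgeries \cite{Po} turn them into embedded copies $L$ and $K$ of $S^1\times S^{n-1}$. The preimage $M$ of a generic value of the Gauss map avoids the double points, so it is unchanged by the surgeries, together with its framing. It lies in a product of two twice-punctured spheres, which is simply connected. Hence $\ell=0$ and $\gamma=\eta$. As $L\times K$ is spin, $\eta\ne0$ by \eqref{eq:G}. The Gauss map of $L\cup K$ is therefore essential, and the link is not split.
\end{proof}

\appendix

\section{Computation of a bordism group}
An element of $\Omega_1(P;\xi)$ is represented by a closed $1$-manifold $M\to P$ with a stable isomorphism $TM\oplus TX\cong TL\oplus TK$. We orient $\xi$ so that the orientation it induces on the intersection curve is that of Section \ref{sec:gamma}. Over $P$ we have $TX\cong TL\oplus JTL$. Along a component $C$ of $M$, the tangent vector and a frame $(e,Je)$ of $TX$ thus give a stable frame of $TL\oplus TK$, and hence a class $[C]^{\mathrm{fr}}\in G$. Twisting $e$ twists $(e,Je)$ twice, so this class does not depend on $e$.

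\begin{Lemma}\label{Lem:bordism}
The assignment $M\mapsto\sum_C([C]^{\mathrm{fr}}+\eta)$ is an isomorphism $\Omega_1(P;\xi)\to G$. It sends the intersection curve to $\gamma$.
\end{Lemma}

\begin{proof}
Suppose that $M$ has $r\geq1$ components and bounds a connected surface $Y\to P$ over which the stable isomorphism extends. Trivializations of $TL$ and $TY$ over $Y$ lift $Y$ to the stable frame bundle, so the lifted boundary is zero in $G$. Along $M$, the trivialization of $TY$ differs from the one given by the normal and tangent vectors by $\chi(Y)\equiv r\pmod2$ full turns in total. Hence $\sum_C[C]^{\mathrm{fr}}=r\eta$, and the assignment is a well-defined homomorphism.

The Atiyah--Hirzebruch spectral sequence gives an exact sequence
\[
H_2(P;\Z)\xrightarrow{\ w_2(\xi)\ }\Z/2\Z\longrightarrow\Omega_1(P;\xi)\longrightarrow H\longrightarrow0,
\]
in which $\Z/2\Z$ is generated by a constant circle with its Lie framing. That circle maps to $\eta$. Moreover $w_2(\xi)=w_2(TL\oplus TK)$, because $TX\cong TL\oplus TL$ is spin over $P$. Comparison with \eqref{eq:G} and the five lemma show that our homomorphism is an isomorphism.

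For the intersection curve, the stable isomorphism is given by the tangent direction and by the linearization $\R\oplus TL\oplus TK\to TX$ of the equation defining $M$. This linearization maps $TL$ to $TL\subset TX$ by minus the identity. Canceling that block leaves, in the frames $e$ and $f$, exactly the loop of matrices which defines $\nu(C)$. Thus $[C]^{\mathrm{fr}}=[C,e,f]+\nu(C)\eta$, and the image of $M$ is \eqref{eq:gamma}.
\end{proof}

\end{document}
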